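\documentclass[10pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ein}{E^{\mathrm{in}}}
\newcommand{\Eout}{E^{\mathrm{out}}}
\newcommand{\phen}{\phi_{\mathrm{en}}}
\newcommand{\phex}{\phi_{\mathrm{ex}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

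\title{Existence of stable perfectly matched layers\\ for strongly hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a stable perfectly matched layer for every strongly hyperbolic system with constant coefficients, in any space dimension, along a flat non-characteristic interface. For these systems, this answers a question left open by Appel\"o, Hagstrom, and Kreiss. The result covers anisotropic elastic media, where classical layers can blow up. The layer is an explicit hyperbolic system, built from the characteristic polynomial, which damps each wave according to its group velocity. Eliminating its auxiliary unknowns leaves a family of scalar equations. From these we prove stability, with and without boundaries, and show that the reflection coefficient decays exponentially with the width of the layer.
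\end{abstract}

\noindent\textbf{\textit{Keywords:}} \emph{perfectly matched layer, hyperbolic system, backward waves, reflection coefficient, Kreiss condition}\\
\textbf{\textit{MSC:}} 35L45, 35L50, 65M12

\section*{Introduction}

Since the work of B\'erenger \cite{Ber94}, perfectly matched layers (PMLs) have been the usual way of truncating unbounded domains in wave simulations, and their stability theory has advanced one equation at a time. A PML is a system of partial differential equations, set in a strip next to the physical domain, which damps the waves entering the strip and reflects none of them at the interface. The classical PML acts according to the sign of the normal \emph{phase} velocity. B\'ecache, Fauqueux, and Joly \cite{BFJ03} showed that it is therefore unstable whenever the medium carries \emph{backward waves}, whose normal phase and group velocities have opposite signs. This happens in anisotropic elasticity.

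Stable layers are known when backward waves can be removed by a change of variables \cite{Hu01} or recognized by their frequency \cite{BJV18}, and for some elastic media \cite{AK06}. Otherwise, stability is obtained by giving up the matching \cite{MP08,TMV14}. Overviews can be found in \cite{HPR11,DK22}. The closest general result is due to Appel\"o, Hagstrom, and Kreiss \cite{AHK06}. They give a family of layers that is perfectly matched and well-posed for all hyperbolic systems, and treat its stability for the Maxwell equations, the linearized Euler equations, and $2\times2$ systems in the plane. They leave open \emph{whether a stable PML exists for an arbitrary wave propagation problem}. To the best of our knowledge, this question has remained open, already for general anisotropic elasticity in two dimensions.

Our route has steps in common with the analysis of lattice Boltzmann boundary conditions by Bellotti \cite{Bel24}. There, the unknown without physical meaning is eliminated, which leaves a \emph{corresponding scalar equation} of higher order. Each boundary is then studied through a reflection coefficient, and the two boundaries decouple as the domain grows. We use the scalar equation to \emph{design} the layer as well as to analyze it. The construction rests on three points.
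\begin{itemize}
\item The product of two derivatives of the characteristic polynomial has the sign of the normal \emph{group} velocity on every sheet. We use this product as the damping coefficient.
\item This coefficient is a differential operator of high order. We divide it by a product of \emph{fast damped wave operators}, whose symbol is almost positive where the physical waves live.
\item The division acts in the same way on all components, so the layer does not mix modes. Matching and stability thus reduce to \emph{one scalar estimate}.
\end{itemize}

We consider $u=u(t,x,y)\in\C^N$, with $x\in\R$ and $y=(y_2,\dots,y_d)\in\R^{d-1}$, solving
\begin{equation}\label{eq:system}\tag{H}
\partial_tu+A\,\partial_xu+\sum_{j=2}^dB_j\,\partial_{y_j}u=f,\qquad u=f=0\quad\text{for } t<0.
\end{equation}
The matrices are constant, and the physical domain is $x<0$. Informally, our results read as follows.

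\begin{theorem*}
Let \eqref{eq:system} be strongly hyperbolic, with $A$ invertible. For every damping strength $\sigma>0$, there is an explicit layer, made of finitely many differential equations with constant coefficients, with the following properties.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|l|l|l|}
\hline
\textsc{Layer} & \textsc{Property} & \textsc{Statement}\\
\hline\hline
$x\in\R$ & $L^2$ bound, uniform in time & Theorem \ref{thm:cauchy}\\
$0<x<\ell\le\infty$ & no exponential growth, uniformly in $\ell$ & Theorem \ref{thm:interface}\\
$x>0$ & exact solution in $x<0$ & Theorem \ref{thm:matching}\\
$0<x<\ell$ & reflection $O(e^{-\delta\ell})$, $\delta>0$, at almost every frequency & Theorem \ref{thm:absorption}\\
\hline
\end{tabular}
\end{center}
\end{theorem*}

The first row implies stability in the sense of \cite{BFJ03,AHK06}. Nothing is assumed on the shape of the slowness surface or on the multiplicity of its sheets. Anisotropic elastodynamics can be written in the required form, see Appendix \ref{app:elasticity}. As in \cite{BFJ03}, the layer has one direction: corners are not treated.

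Section \ref{sec:layer} introduces the layer, and Section \ref{sec:scalar} turns it into scalar equations. These give stability in Section \ref{sec:stability}, then matching and absorption in Section \ref{sec:reflection}. Section \ref{sec:conclusions} lists what remains to be done. The two longer proofs are in Appendix \ref{app:proofs}.

\section{Hyperbolic system and layer}\label{sec:layer}

We describe the characteristic polynomial in Section \ref{sec:polynomial}, the equations of the layer in Section \ref{sec:bulk}, and its outer boundary in Section \ref{sec:wall}.

\subsection{Characteristic polynomial}\label{sec:polynomial}

For $k=(\xi,\eta)\in\R\times\R^{d-1}$ and $z=(z_0,z_1,z')\in\C^{1+d}$, set
\[
H(k):=\xi A+\sum_{j\ge2}\eta_jB_j,\qquad \cL(z):=z_0\Id+z_1A+\sum_{j\ge2}z_jB_j .
\]
Fix $c_0$ such that $\|H(k)\|\le c_0|k|$. We make two assumptions throughout.
\begin{itemize}
\item \emph{Strong hyperbolicity} \cite{KL89}. There is $K\ge1$ such that, for every real $k$, some Hermitian matrix $S(k)$ with $K^{-1}\le S(k)\le K$ makes $S(k)H(k)$ Hermitian. For symmetric systems, $S=\Id$.
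\item \emph{Non-characteristic interface.} The matrix $A$ is invertible.
\end{itemize}
We can then write
\[
\cL(z)=A\,\bigl(z_1-M(z_0,z')\bigr),\qquad M(z_0,z'):=-A^{-1}\Bigl(z_0\Id+\sum_{j\ge2}z_jB_j\Bigr).
\]
Let $P$ be the product of the distinct irreducible factors of $\det\cL$, normalized to be monic in $z_0$, and let $n$ be its degree. It is homogeneous. It has real coefficients because $\det\cL$ does, the eigenvalues of $H(k)$ being real. If $n=1$, then \eqref{eq:system} consists of identical transport equations, and a plain damping term is a stable PML. We thus assume $n\ge2$ and set $m:=2n-2$. We write $\partial_0,\partial_1$ for the derivatives in $z_0,z_1$.

\begin{lemma}[Elimination]\label{lem:elimination}
There is a homogeneous matrix polynomial $J$ of degree $n-1$ such that $J\cL=\cL J=P\,\Id$. Moreover, $P(z_0,M(z_0,z'),z')=0$ and
\begin{equation}\label{eq:HF}
\partial_1P\;\Id=\partial_0P\;A-\cL\,(\partial_0J)\,A+(\partial_1J)\,\cL .
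\end{equation}
\end{lemma}

\begin{proof}
For real $k$, the matrix $-H(k)$ is diagonalizable and its eigenvalues are roots of $P(\cdot,k)$. Hence $P(-H(k),k)=0$, and this polynomial identity extends to complex $k$. Dividing $P(z_0,k)\Id-P(-H(k),k)$ by $z_0+H(k)$ gives $J$.

The identity $P\,\Id=JA\,(z_1-M)$ shows that $z_1-M$ is a right factor of $P\,\Id$, seen as a polynomial in $z_1$. So $P$ annihilates $M$. Finally, differentiation gives $\partial_1P\,\Id=JA+(\partial_1J)\cL$ and $J=\partial_0P\,\Id-\cL\,\partial_0J$, whence \eqref{eq:HF}.
\end{proof}

Identity \eqref{eq:HF} is a polynomial form of the Hellmann--Feynman formula for the group velocity.

\subsection{Equations of the layer}\label{sec:bulk}

We introduce the homogeneous polynomials of degree $m$
\begin{equation}\label{eq:p}
p:=(-1)^{n-1}\,\partial_0P\;\partial_1P,\qquad \Gamma(z_0,z'):=A\;p\bigl(z_0,M(z_0,z'),z'\bigr).
\end{equation}
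Fix \emph{distinct} speeds $c_1,\dots,c_{n-1}\ge9nc_0$, a damping strength $\sigma>0$, and a frequency shift $\alpha>0$. The layer occupies $x\in I$ and the whole computational domain is $x\in\Omega$, in one of three configurations:
\[
I=\Omega=\R,\qquad\text{or}\qquad I=(0,\ell)\ \text{ and }\ \Omega=(-\infty,\ell),\ \text{ with }\ell<\infty\text{ or }\ell=\infty .
\]
With auxiliary unknowns $w_1,\dots,w_{n-1}\in\C^N$ and $w_0:=u$, the equations are
\begin{align}
\cL(\partial_t,\partial_x,\partial_y)\,u+\sigma\,\mathbf 1_I\,\Gamma(\partial_t,\partial_y)\,w_{n-1}&=f &&\text{for } x\in\Omega,\tag{L-U}\label{eq:LU}\\
\bigl((\partial_t+\alpha)^2-c_j^2\Delta_{x,y}\bigr)w_j&=w_{j-1} &&\text{for } x\in I,\qquad w_j=0\ \text{ for } x\in\partial I,\tag{L-W}\label{eq:LW}
\end{align}
where $1\le j\le n-1$. All unknowns vanish for $t<0$. The shift $\alpha$ goes back to Kuzuoglu and Mittra \cite{KM96}. The idea of matching a layer by changing the exponents of the modes while keeping their shapes is that of \cite{Hag03,AHK06}.

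\subsection{Outer boundary}\label{sec:wall}

Let $\tau=\gamma+i\omega$ with $\gamma>0$. By hyperbolicity, $M(\tau,i\eta)$ has no imaginary eigenvalue. We call \emph{outgoing} the eigenvalues with negative real part and \emph{incoming} the others. The corresponding spectral subspaces are $\Eout$ and $\Ein$. By continuity from $\eta=0$, the dimension of $\Ein$ is the number $N_-$ of negative eigenvalues of $A$.

When $\ell<\infty$, we close the problem with
\begin{equation}\label{eq:wall}\tag{W-BC}
\mathsf B\,u=0\quad\text{at } x=\ell .
\end{equation}
Here $\mathsf B\in\C^{N_-\times N}$ is any matrix satisfying the uniform Kreiss condition \cite{Kre70} for the \emph{original} system:
\begin{equation}\label{eq:kreiss}
|a|\le C\,|\mathsf Ba|\qquad\text{for all } a\in\Ein,\ \gamma>0,\ \omega\in\R,\ \eta\in\R^{d-1}.
\end{equation}
For symmetric systems, one can take the orthogonal projection onto the negative subspace of $A$. Indeed, $\langle Aa,a\rangle=-2\gamma\int_{-\infty}^0|e^{xM}a|^2\,\dd x\le0$ for $a\in\Ein$.

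From now on, $C$ denotes constants that depend only on $A$, the $B_j$, the $c_j$, and $\mathsf B$. \emph{All the statements below assume}
\begin{equation}\label{eq:small}
\eps:=\sigma/\alpha\le\eps_0,
\end{equation}
where $\eps_0>0$ is a small constant with the same dependence. Any $\sigma$ is allowed, provided $\alpha$ is chosen accordingly.

\section{Corresponding scalar equations}\label{sec:scalar}

We take the Laplace transform in $t$ and the Fourier transform in $y$. Solutions are always understood through these transforms. The dual variables are $\zeta=(\tau,\eta)\ne0$, with $\tau=\gamma+i\omega$, $\gamma\ge0$, and $|\zeta|:=|\tau|+|\eta|$. We abbreviate $M:=M(\tau,i\eta)$ and $p(\kappa):=p(\tau,\kappa,i\eta)$, and set
\[
s:=\tau+\alpha,\qquad Q(\lambda):=\prod_{j=1}^{n-1}\bigl(s^2+c_j^2(|\eta|^2-\lambda^2)\bigr),\qquad r(\xi):=\frac1{Q(i\xi)} .
\]
Equations \eqref{eq:LW} give $\hat w_{n-1}=\cR\hat u$. Here $\cR:=r(\sqrt{-\partial_x^2})$ is the \emph{scalar} operator on $L^2(I)$ defined from the Dirichlet Laplacian. What is left is
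\begin{equation}\label{eq:vector}
\hat u'-M\hat u+\sigma\,\mathbf 1_I\,p(M)\,\cR\hat u=A^{-1}\hat f .
\end{equation}
In a basis where $M$ is triangular, so is \eqref{eq:vector}. Its diagonal consists of the \emph{corresponding scalar equations}
\begin{equation}\label{eq:scalar}\tag{S}
\phi'-\kappa\phi+\sigma\,p(\kappa)\,\mathbf 1_I\,\cR\phi=F,
\end{equation}
where $\kappa$ is an eigenvalue of $M$. Note that $|\kappa|\le C|\zeta|$ and $|p(\kappa)|\le C|\zeta|^m$. We study the factors $r$ and $p$ in turn.

\subsection{Auxiliary waves}

We call $\xi\in\R$ \emph{resonant} if $|\omega|>3c_0|k|$, where $k=(\xi,\eta)$.

\begin{lemma}[Properties of $r$]\label{lem:filter}
For all $\xi\in\R$, the following hold.
\begin{itemize}
\item[(a)] \emph{Size.} $C^{-1}(\alpha+|\tau|+|k|)^{-m}\le|r(\xi)|\le C\alpha^{-1}(|\tau|+|k|)^{1-m}$.
\item[(b)] \emph{Phase.} If $\xi$ is not resonant, then $|\arg r(\xi)|\le\pi/6$.
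\item[(c)] \emph{Distance to the modes.} If $\xi$ is resonant, then $|i\xi-\kappa|\ge|\zeta|/C$ for every eigenvalue $\kappa$ of $M$.
\item[(d)] \emph{Complex shifts.} For real $\nu$ with $|\nu|\le\alpha$, we have $|Q(\nu+i\xi)/Q(i\xi)-1|\le C|\nu|/\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The lower bound is clear. The number $Q(i\xi)$ is the product of the $m$ factors $s\pm ic_j|k|$, each of modulus at least $\re s\ge\alpha$. Any two of them determine $s$ and $|k|$ linearly, since the $\pm c_j$ are distinct. So all but at most one have modulus at least $(|s|+|k|)/C$. Finally, $|s|\ge|\tau|$.

(b) If $\omega=0$, then $r(\xi)>0$. Otherwise, write $s^2+c_j^2|k|^2=(\re s)^2+(c_j^2|k|^2-\omega^2)+2i\omega\re s$. The real part is at least $2\re s\,(c_j^2|k|^2-\omega^2)^{1/2}$. The modulus of the argument is thus at most
\[
\arcsin\frac{|\omega|}{c_j|k|}\le\arcsin\frac1{3n}\le\frac{\pi}{6n},
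\]
and there are $n-1$ such factors.

(c) Let $e$ be a unit eigenvector for $\kappa$. Then $c_0|i\xi-\kappa|\ge|A(i\xi-M)e|=|\tau e+iH(k)e|\ge\frac23|\tau|$. Moreover, $|\zeta|\le C|\tau|$ when $\xi$ is resonant.

(d) As in (a), $|s^2+c_j^2|k|^2|\ge\alpha(|s|+|k|)/C$. Replacing $i\xi$ by $\nu+i\xi$ changes this factor by at most $C|\nu|(\alpha+|k|)$, and $|s|\ge\alpha$.
\end{proof}

\subsection{Damping coefficient}

The next lemma is the heart of the construction. It says that $p$ has the right sign, up to an error proportional to the decay rate that the mode already has. It holds across glancing points and crossings of sheets. Let $\eps_*:=1/(4K^2)$.

\begin{lemma}[Sign of $p$]\label{lem:sign}
Let $\kappa=\rho+i\xi$ and $z=(\tau,\kappa,i\eta)$. Assume that $|\cL(z)e|\le\eps_*\gamma$ for some unit vector $e$. Then $\gamma\le C|\rho|$, and there is a sign $\varsigma\in\{\pm1\}$ such that $\varsigma\rho\le0$ and
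\begin{equation}\label{eq:sign}
\varsigma\re\bigl(b\,p(\kappa)\bigr)\ge\tfrac12|b\,p(\kappa)|-C|\rho|\,|b|\,|z|^{m-1}\qquad\text{whenever }|\arg b|\le\pi/3 .
\end{equation}
If $\rho=0$, there is a real $v$ with $\varsigma v\ge0$ such that, at $\mathsf z=(\omega,\xi,\eta)$,
\begin{equation}\label{eq:real}
\partial_1P(\mathsf z)=v\,\partial_0P(\mathsf z),\qquad p(\kappa)=v\,\partial_0P(\mathsf z)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf z=(\omega,\xi,\eta)$. We use the scalar product $(a,a'):=\langle S(\xi,\eta)a,a'\rangle$, for which $\cL(\mathsf z)$ is self-adjoint, and set $v:=\re(Ae,e)/(e,e)$. Then $|v|\le C$. Since $\cL(z)=\gamma+\rho A+i\cL(\mathsf z)$, the real part of $(\cL(z)e,e)$ gives
\[
|\gamma+\rho v|\le K^2\eps_*\gamma=\gamma/4 .
\]
Hence $\rho v\le0$ and $\gamma\le C|\rho|$. It follows that $|\cL(\mathsf z)e|\le C|\rho|$ and $|z-i\mathsf z|\le C|\rho|$.

We evaluate \eqref{eq:HF} at $\mathsf z$, apply it to $e$, take the scalar product with $e$, and keep the real part. By self-adjointness, each of the last two terms contains the vector $\cL(\mathsf z)e$. We obtain
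\[
|\partial_1P(\mathsf z)-v\,\partial_0P(\mathsf z)|\le C|\rho|\,|z|^{n-2}.
\]
By homogeneity, $p(i\mathsf z)=\partial_0P(\mathsf z)\,\partial_1P(\mathsf z)$. Therefore
\[
|p(\kappa)-v\,\partial_0P(\mathsf z)^2|\le C|\rho|\,|z|^{m-1}.
\]
Since $\rho v\le0$, we can choose $\varsigma$ with $\varsigma\rho\le0\le\varsigma v$. Then $\varsigma p(\kappa)$ is within $C|\rho||z|^{m-1}$ of a non-negative number. This gives \eqref{eq:sign}, as $\re b\ge|b|/2$. For $\rho=0$, the last two displays are \eqref{eq:real}.
\end{proof}

Lemma \ref{lem:sign} applies in particular to the eigenvalues of $M$. For $\gamma>0$, we have $\varsigma=1$ for the outgoing ones and $\varsigma=-1$ for the incoming ones. In \eqref{eq:real}, $v$ is the normal group velocity as soon as $\partial_0P(\mathsf z)\ne0$. The factor $\partial_0P$ is the multiplier of Leray and G{\aa}rding, see \cite{Cou20}.

\begin{remark}[Link with the classical layer]
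For $P=z_0^2-z_1^2-z_2^2$, we find $p=4z_0z_1$. On the cone $|k|=|\omega|\gg\alpha$, the layer replaces $\kappa$ by $\kappa-\sigma pr\approx\kappa(1+\sigma'/\tau)$, with $\sigma'=4\sigma/(c_1^2-1)$. This is B\'erenger's stretching.
\end{remark}

\section{Stability of the layer}\label{sec:stability}

We first consider a layer filling the whole space, in Section \ref{sec:inside}. The interface and the outer boundary are added in Section \ref{sec:interface}.

\subsection{Inside the layer}\label{sec:inside}

For $I=\R$, a Fourier transform in $x$ turns \eqref{eq:LU}--\eqref{eq:LW} into $\cL_\sigma\hat u=\hat f$, where
\[
\cL_\sigma(\tau,k):=\tau+iH(k)+\sigma\,r(\xi)\,A\,p(M).
\]

\begin{theorem}[Stability of the Cauchy problem]\label{thm:cauchy}
For all $\gamma>0$, $\omega\in\R$, and $k\in\R^d$, the matrix $\cL_\sigma$ is invertible and $\|\cL_\sigma^{-1}\|\le C/\gamma$. When $I=\R$, the solution satisfies
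\[
\|u(t)\|_{L^2(\R^d)}\le C\int_0^t\|f(t')\|_{L^2(\R^d)}\,\dd t'\qquad\text{for all } t\ge0 .
\]
\end{theorem}

\begin{proof}
Set $Z:=|\tau|+|k|$ and $r:=r(\xi)$. Lemma \ref{lem:filter}(a) gives $\sigma|r|Z^{m-1}\le C\eps$. We have
\[
\cL_\sigma=A\,q(M),\qquad q(\kappa):=i\xi-\kappa+\sigma r\,p(\kappa).
\]
On the disk $|\kappa-i\xi|\le Z$, we have $|\sigma rp(\kappa)|\le C\eps Z$. By Rouch\'e's theorem, $q$ has a root $\kappa_*$ with $|\kappa_*-i\xi|\le C\eps Z$. Let $p_*(\kappa):=(p(\kappa)-p(\kappa_*))/(\kappa-\kappa_*)$. This is a homogeneous polynomial of degree $m-1$ in $(\tau,\kappa,\kappa_*,\eta)$, and $q(\kappa)=(\kappa_*-\kappa)(1-\sigma rp_*(\kappa))$. Thus
\[
\cL_\sigma=\cL(\tau,\kappa_*,i\eta)\,\bigl(\Id-\sigma rp_*(M)\bigr),\qquad\|\sigma rp_*(M)\|\le C\eps\le\tfrac12 .
\]

Suppose that $|\cL(\tau,\kappa_*,i\eta)e|\le\eps_*\gamma$ for a unit vector $e$. Then $|\tau|\le\frac14|\tau|+c_0|k|+C\eps Z$. For small $\eps_0$, this implies $|\tau|\le3c_0|k|$, so $\xi$ is not resonant and $|\arg r|\le\pi/6$. By Lemma \ref{lem:sign}, $\rho:=\re\kappa_*$ is not zero. The real part of $q(\kappa_*)=0$ and \eqref{eq:sign} give
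\[
-|\rho|=\varsigma\rho=\varsigma\sigma\re\bigl(r\,p(\kappa_*)\bigr)\ge-C\eps|\rho|,
\]
which is impossible for small $\eps_0$. Hence $\|\cL_\sigma^{-1}\|\le2/(\eps_*\gamma)$.

For the bound in time, we use the argument of LeVeque and Trefethen \cite{LT84}. Fix $k$. Each entry $g$ of $\cL_\sigma^{-1}$ is a rational function of $\tau$, of degree at most $N(m+1)$, which vanishes at infinity. On the line $\gamma=1/t$, its real and imaginary parts have a bounded number of intervals of monotonicity. Their total variation is thus at most $C\sup|g|\le Ct$. The inverse Laplace transform of $g$ equals
\[
-\frac1{2\pi it}\int_{\re\tau=1/t}e^{\tau t}g'(\tau)\,\dd\tau ,
\]
so it is bounded by $C$, uniformly in $t$ and $k$. Duhamel's formula and Plancherel's theorem conclude.
\end{proof}

\begin{remark}[The layer is hyperbolic]
For $I=\R$, the unknown $w_{n-1}$ solves a single system of order $m+1$, monic in $\partial_t$, with symbol $Q(i\xi)\cL_\sigma$. This symbol is invertible for $\gamma>0$. So no mode of the full system grows exponentially, auxiliary ones included. The system is hyperbolic in the sense of G{\aa}rding, and has finite speed of propagation.
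\end{remark}

\subsection{With the interface and the outer boundary}\label{sec:interface}

A mode with $\varsigma=1$ enters an interval at its left end and exits at its right end. The opposite holds for $\varsigma=-1$. We write $\phen$ and $\phex$ for the values of $\phi$ at the entrance and at the exit, with the value $0$ at an infinite end.

\begin{proposition}[Scalar estimate]\label{prop:scalar}
Let $\gamma\ge0$, and let $\kappa$ be an eigenvalue of $M$, with $\varsigma$ given by Lemma \ref{lem:sign}. Let $I$ be a bounded interval or a half-line. If $\phi\in H^1(I)$ solves \eqref{eq:scalar} on $I$, then
\begin{equation}\label{eq:estimate}
|\phex|^2+|\re\kappa|\,\|\phi\|^2+\sigma|p(\kappa)|\,\langle|\cR|\phi,\phi\rangle\le2|\phen|^2+3|\langle F,\phi\rangle|+\frac{\|F\|^2}{|\zeta|} .
\end{equation}
\end{proposition}

The proof is in Appendix \ref{app:scalar}. The difficulty is that the ends of $I$ excite resonant wavenumbers, on which $r$ has no sign. By Lemma \ref{lem:filter}(c), these wavenumbers are far from the mode, so their contribution is a small multiple of the other terms.

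\begin{theorem}[Stability with boundaries]\label{thm:interface}
Let $I=(0,\ell)$ with $0<\ell\le\infty$, and impose \eqref{eq:wall} if $\ell<\infty$. For every $\gamma>0$ and $\hat f\in L^2(\Omega)$, equation \eqref{eq:vector} has a unique solution $\hat u\in H^1(\Omega)$, and
\begin{equation}\label{eq:resolvent}
\gamma\|\hat u\|\le C\,(|\zeta|/\gamma)^{N-1}\|\hat f\| .
\end{equation}
Consequently, if the right-hand side below is finite for all $\gamma>0$, the layer problem has a unique solution vanishing for $t<0$, and
\[
\gamma\,\|e^{-\gamma t}u\|_{L^2}\le C\sum_{|\beta|\le N-1}\gamma^{-|\beta|}\,\|e^{-\gamma t}\partial_{t,y}^\beta f\|_{L^2}\qquad\text{for all }\gamma>0 .
\]
The norms are taken on $\R\times\Omega\times\R^{d-1}$, and $C$ does not depend on $\ell$.
\end{theorem}

Taking $\gamma=1/T$ shows that the solution grows at most polynomially in the final time $T$. The source may be located inside the layer.

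\begin{proof}
We start with \eqref{eq:scalar} on $\Omega$. Lemma \ref{lem:sign} gives $|\re\kappa|\ge\gamma/C$, and $|\zeta|\ge\gamma$. So \eqref{eq:estimate} and Young's inequality yield, on $I$,
\[
|\phex|^2+\gamma\|\phi\|^2\le C\bigl(|\phen|^2+\|F\|^2/\gamma\bigr).
\]
The same bound holds on $(-\infty,0)$, where there is no layer term, upon multiplying the equation by $\bar\phi$. If $\kappa$ is incoming and $\ell<\infty$, we prescribe $\phi(\ell)=g$. Otherwise, we prescribe nothing and set $g:=0$. Chaining the two bounds at $x=0$, we get
\begin{equation}\label{eq:chain}
\gamma\|\phi\|_{L^2(\Omega)}+\sqrt\gamma\,|\phi(\ell)|\le C\bigl(\|F\|_{L^2(\Omega)}+\sqrt\gamma\,|g|\bigr).
\end{equation}
By Lemma \ref{lem:filter}(a), $\|\phi'\|\le\|F\|+C|\zeta|\|\phi\|$. These estimates are uniform when $\sigma$ decreases to $0$, and for $\sigma=0$ the problem is uniquely solvable in $H^1(\Omega)$. By the method of continuity, it is uniquely solvable for our $\sigma$.

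Now take an orthonormal basis in which $M$ is upper triangular and whose first $N_-$ vectors span $\Ein$. The coordinate $\phi_j$ of $\hat u$ solves \eqref{eq:scalar} for the $j$-th diagonal entry of $M$. Its source $F_j$ depends only on $\hat f$ and on the $\phi_l$ with $l>j$. As $\|M\|+\sigma\|p(M)\|\|\cR\|\le C|\zeta|$, we have
\[
\|F_j\|\le C\Bigl(\|\hat f\|+|\zeta|\sum_{l>j}\|\phi_l\|\Bigr).
\]
We first solve for the outgoing coordinates $\phi_N,\dots,\phi_{N_-+1}$. If $\ell<\infty$, write $\hat u(\ell)=a+b$ with $a\in\Ein$ and $b\perp\Ein$. The vector $b$ is now known. By \eqref{eq:kreiss}, condition \eqref{eq:wall} determines $a$ uniquely, with $|a|\le C|b|$. We then solve for $\phi_{N_-},\dots,\phi_1$. By downward induction, \eqref{eq:chain} gives
\[
\gamma\|\phi_j\|+\sqrt\gamma\,|\phi_j(\ell)|\le C(|\zeta|/\gamma)^{N-j}\|\hat f\|,
\]
whence \eqref{eq:resolvent}.

Equations \eqref{eq:vector} and \eqref{eq:wall} thus define isomorphisms on $H^1(\Omega)$ that are holomorphic in $\tau$ and continuous in $\eta$. So are their inverses. The last claim follows from the theorems of Paley--Wiener and Plancherel.
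\end{proof}

\section{Matching and absorption}\label{sec:reflection}

We show that the interface does not reflect, and then measure the reflection caused by the outer boundary.

\subsection{Semi-infinite layer}

\begin{theorem}[Perfect matching]\label{thm:matching}
Let $\ell=\infty$, and let $f$ be supported in $x\le0$. In the region $x<0$, the solution $u$ of \eqref{eq:LU}--\eqref{eq:LW} coincides with the solution of \eqref{eq:system} on the whole space.
\end{theorem}

\begin{proof}
Let $\gamma>0$, and let $\Pi$ be the projection onto $\Ein$ along $\Eout$. It commutes with $M$, $p(M)$, and $\cR$. So $\Pi\hat u$ solves \eqref{eq:vector} on $I$ with zero source. We triangularize $M$ on $\Ein$. Incoming modes enter $I$ at infinity, so \eqref{eq:estimate} shows that the coordinates of $\Pi\hat u$ vanish on $I$, one after the other. Hence $\Pi\hat u(0)=0$.

The solution of \eqref{eq:system} satisfies the same condition. The difference $h$ of the two solutions is square integrable on $x<0$ and solves $h'=Mh$ there. So $h(0)\in\Ein$. Since $\Pi h(0)=0$, we conclude that $h=0$.
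\end{proof}

\subsection{Reflection coefficient of a finite layer}

We now take $\gamma=0$, that is, we look at time-harmonic waves.

\begin{definition}[Regular frequency]
A real frequency $(\omega,\eta)$ is \emph{regular} if the roots of $\kappa\mapsto P(i\omega,\kappa,i\eta)$ are simple.
\end{definition}

The polynomial $P$ has no repeated factor, and its leading coefficient in $z_1$ is a non-zero constant. Its discriminant in $z_1$ is therefore not identically zero, and all frequencies outside a proper algebraic cone are regular.

At a regular frequency, $M$ is diagonalizable by Lemma \ref{lem:elimination}. An eigenvalue $\kappa$ is either \emph{evanescent}, with $\re\kappa\ne0$, or \emph{propagating}. In the second case $\partial_1P\ne0$, so \eqref{eq:real} gives $v\ne0$ and $p(\kappa)\ne0$, and $\dd\kappa/\dd\tau=-1/v$. The sums of the eigenspaces with $\varsigma=1$ and $\varsigma=-1$ are thus the limits of $\Eout$ and $\Ein$ as $\gamma\downarrow0$. We keep these names for them. Condition \eqref{eq:kreiss} passes to the limit and defines the reflection coefficient $R_0:\Eout\to\Ein$ of the outer boundary, through $\mathsf B(b+R_0b)=0$.

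\begin{theorem}[Absorption]\label{thm:absorption}
Let $(\omega,\eta)$ be regular, $\gamma=0$, and $\ell<\infty$. For every $b\in\Eout$, equation \eqref{eq:vector} on $(0,\ell)$, with $\hat f=0$ and \eqref{eq:wall}, has a unique solution whose outgoing part at $x=0$ is $b$. Its incoming part at $x=0$ is
\[
R_\ell\,b=T_\ell\,R_0\,T_\ell\,b,
\]
where $T_\ell$ acts on the eigenspace of each $\kappa$ as a number $t_\ell(\kappa)$. These numbers satisfy
\begin{equation}\label{eq:rate}
|t_\ell(\kappa)|\le\min\bigl\{\sqrt2,\ C_*e^{-\delta(\kappa)\ell}\bigr\},\qquad
\delta(\kappa):=\eps_1\min\Bigl\{\alpha,\ |\re\kappa|+\frac{\sigma|p(\kappa)|}{(\alpha+|\zeta|)^m}\Bigr\}>0 .
\end{equation}
Here $\eps_1>0$ depends only on $A$, the $B_j$, and the $c_j$. The constant $C_*$ may also depend on $\zeta,\alpha,\sigma$, but not on $\ell$.
\end{theorem}

For a propagating wave, forward or backward, the rate is
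\[
\delta(\kappa)=\eps_1\,\sigma\,|v|\;\frac{\partial_0P(\mathsf z)^2}{(\alpha+|\zeta|)^m}.
\]
In a given regular direction, it is bounded below by a positive multiple of $\sigma$ at all frequencies $|\zeta|\ge\alpha$. The proof is in Appendix \ref{app:absorption} and has three steps.
\begin{enumerate}
\item We eliminate $\phi$ in favor of $w=\cR\phi$. This gives an ordinary differential equation, whose \emph{characteristic roots avoid a strip} around the imaginary axis.
\item Proposition \ref{prop:scalar} shows that each end of the layer, taken alone, has a \emph{non-zero boundary determinant}.
\item The \emph{coupling between the two ends} is then exponentially small, as for the two boundaries in \cite{Bel24}.
\end{enumerate}

\section{Conclusions and perspectives}\label{sec:conclusions}

Every strongly hyperbolic system with constant coefficients has a \emph{stable PML} along a flat non-characteristic interface. Backward waves are therefore no obstruction to the existence of such a layer. The essential step was to take the damping from the scalar characteristic polynomial, which encodes the group velocities of all sheets at once.

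Two directions remain open. The first is theoretical. We have not treated corners, two facing layers of finite width, variable profiles $\sigma(x)$, or general characteristic interfaces. Moreover, Theorem \ref{thm:interface} loses tangential derivatives, unlike Theorem \ref{thm:cauchy}, and we do not know whether this is necessary. The second is practical. We have not optimized $\eps_0$, $\eps_1$, or the speeds $c_j$, and we have not tested the layer numerically. Large speeds restrict the time step of explicit schemes and weaken the absorption. For a given medium, one should look for a polynomial of lower degree that still satisfies Lemma \ref{lem:sign}.

\appendix

\section{Proofs}\label{app:proofs}

The reflection $x\mapsto-x$ replaces $A$ by $-A$ and $(\kappa,p(\kappa),\varsigma)$ by $(-\kappa,-p(\kappa),-\varsigma)$. We choose all constants so that they hold for both systems. Below, $\rho:=\re\kappa$ and $p:=p(\kappa)$. Lemma \ref{lem:filter}(a) gives, for all $\xi\in\R$,
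\begin{equation}\label{eq:size}
\sigma|r(\xi)|\,|\zeta|^{m-1}\le C\eps,\qquad\sigma|p\,r(\xi)|\le C\eps|\zeta| .
\end{equation}

\subsection{Proof of Proposition \ref{prop:scalar}}\label{app:scalar}

By translation and reflection, we may take $I=(0,\ell)$ with $\ell\le\infty$. If $\ell=\infty$, let $\mu$ be the Lebesgue measure on $\R$. Otherwise, let $\mu$ give mass $\pi/\ell$ to each point of $(\pi/\ell)\Z$. For $h\in L^2(I)$, set
\[
\tilde h(\xi):=\int_Ie^{-i\xi x}h(x)\,\dd x,\qquad h^\circ(\xi):=\tilde h(\xi)-\tilde h(-\xi).
\]
We apply Parseval's identity to the extension of $h$ by zero and to its odd extension. The latter diagonalizes the Dirichlet Laplacian. This gives
\[
\|h\|^2=\frac1{2\pi}\int|\tilde h|^2\,\dd\mu=\frac1{4\pi}\int|h^\circ|^2\,\dd\mu,\qquad
\langle\cR h,h\rangle=\frac1{4\pi}\int r\,|h^\circ|^2\,\dd\mu .
\]
Let $\Xi$ be the set of non-zero resonant $\xi$. It is symmetric and $\mu(\Xi)\le C|\zeta|$, whatever $\ell$. The point $\xi=0$ plays no role, because $h^\circ(0)=0$. Define
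\[
X:=\sigma|p|\,\langle|\cR|\phi,\phi\rangle=\frac\sigma{4\pi}\int|pr|\,|\phi^\circ|^2\,\dd\mu,\qquad
X_\Xi:=\frac\sigma{4\pi}\int_\Xi|pr|\,|\phi^\circ|^2\,\dd\mu .
\]

We multiply \eqref{eq:scalar} by $2\varsigma\bar\phi$, integrate over $I$, and take the real part:
\[
|\phex|^2+2|\rho|\,\|\phi\|^2+2\varsigma\sigma\re\bigl(p\langle\cR\phi,\phi\rangle\bigr)=|\phen|^2+2\varsigma\re\langle F,\phi\rangle .
\]
For non-resonant $\xi$, Lemma \ref{lem:filter}(b), \eqref{eq:sign}, and \eqref{eq:size} give $2\varsigma\sigma\re(pr)\ge\sigma|pr|-C\eps|\rho|$. For resonant $\xi$, we only use $2\varsigma\sigma\re(pr)\ge-2\sigma|pr|$. Hence
\begin{equation}\label{eq:energy}
|\phex|^2+(2-C\eps)|\rho|\,\|\phi\|^2+X\le|\phen|^2+2|\langle F,\phi\rangle|+3X_\Xi .
\end{equation}

It remains to bound $X_\Xi$. Integrating \eqref{eq:scalar} against $e^{-i\xi x}$ yields
\[
(i\xi-\kappa)\,\tilde\phi(\xi)=\phi(0)-e^{-i\xi\ell}\phi(\ell)+\tilde F(\xi)-\sigma p\,\widetilde{\cR\phi}(\xi),
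\]
where the second term on the right is absent if $\ell=\infty$. By \eqref{eq:size}, $\|\sigma p\cR\phi\|^2\le C\eps|\zeta|X$. Lemma \ref{lem:filter}(c) and Parseval's identity then give
\[
\int_\Xi|\phi^\circ|^2\,\dd\mu\le4\int_\Xi|\tilde\phi|^2\,\dd\mu\le\frac C{|\zeta|^2}\Bigl(|\zeta|\bigl(|\phen|^2+|\phex|^2\bigr)+\|F\|^2+\eps|\zeta|X\Bigr).
\]
Using \eqref{eq:size} once more, we obtain
\[
X_\Xi\le C\eps\Bigl(|\phen|^2+|\phex|^2+\frac{\|F\|^2}{|\zeta|}+X\Bigr).
\]
We insert this into \eqref{eq:energy}:
\[
(1-C\eps)\bigl(|\phex|^2+|\rho|\,\|\phi\|^2+X\bigr)\le(1+C\eps)|\phen|^2+2|\langle F,\phi\rangle|+C\eps\frac{\|F\|^2}{|\zeta|} .
\]
This is \eqref{eq:estimate} as soon as $C\eps_0\le1/3$.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:absorption}}\label{app:absorption}

Since $M$ is diagonalizable, \eqref{eq:vector} splits into copies of \eqref{eq:scalar} with $F=0$. It suffices to show that each of them has a unique solution with $\phen=1$, and that $t_\ell(\kappa):=\phex$ satisfies \eqref{eq:rate}. The formula for $R_\ell$ then follows from \eqref{eq:wall}. By reflection, we may assume $\varsigma=1$.

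In terms of $w=\cR\phi$, so that $\phi=Q(\partial_x)w$, the problem reads
\begin{equation}\label{eq:ode}
\bigl((\partial_x-\kappa)Q(\partial_x)+\sigma p\bigr)w=0,\qquad\beta_0(w)=(0,\dots,0,1),\qquad\beta_1(w(\cdot+\ell))=0,
\end{equation}
where
\[
\beta_1(w):=\bigl(w^{(2l)}(0)\bigr)_{0\le l\le n-2}\in\C^{n-1},\qquad\beta_0(w):=\bigl(\beta_1(w),\,Q(\partial_x)w(0)\bigr)\in\C^n .
\]
This is an equation of order $2n-1$ with $2n-1$ boundary conditions. At a regular frequency, $\rho\ne0$ or $p\ne0$, and $|\cR|$ is injective. So \eqref{eq:estimate} has the following consequence.
\begin{quote}
(U) On a bounded interval or a half-line, an $H^1$ solution of \eqref{eq:scalar} with $F=0$ and $\phen=0$ is zero.
\end{quote}
Therefore \eqref{eq:ode} is uniquely solvable. Estimate \eqref{eq:estimate} also gives $|t_\ell|\le\sqrt2$.

\emph{Step 1: characteristic roots.} Write $\delta:=\delta(\kappa)$. We claim that $(\lambda-\kappa)Q(\lambda)+\sigma p$ has no root $\lambda=\nu+i\xi$ with $|\nu|\le\delta$. Suppose that it has one. Since $|\rho|\le C|\zeta|$ and $\sigma|p|(\alpha+|\zeta|)^{-m}\le C\sigma|\zeta|/\alpha$, we have
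\[
|\nu|\le\eps_1\alpha\qquad\text{and}\qquad|\nu|\le C\eps_1|\zeta| .
\]
For small $\eps_1$, Lemma \ref{lem:filter}(d) shows that $Q(\lambda)\ne0$ and that $b:=1/Q(\lambda)$ satisfies $|b/r(\xi)-1|\le C\eps_1$. As $\lambda=\kappa-\sigma pb$, \eqref{eq:size} gives
\[
|i\xi-\kappa|\le C(\eps+\eps_1)|\zeta| .
\]
For small $\eps_0$ and $\eps_1$, Lemma \ref{lem:filter}(c) implies that $\xi$ is not resonant, whence $|\arg b|\le\pi/3$. Also $|\xi|\le C|\zeta|$, so $|b|\ge(\alpha+|\zeta|)^{-m}/C$ by Lemma \ref{lem:filter}(a). Now \eqref{eq:sign} and \eqref{eq:size} yield
\[
-\nu=|\rho|+\sigma\re(pb)\ge\tfrac12\bigl(|\rho|+\sigma|pb|\bigr)\ge\frac1C\Bigl(|\rho|+\frac{\sigma|p|}{(\alpha+|\zeta|)^m}\Bigr).
\]
The right-hand side exceeds $\delta$ if $\eps_1<1/C$, a contradiction.

\emph{Step 2: each end taken alone.} By Step 1, the solutions of the differential equation in \eqref{eq:ode} form a space $W^-\oplus W^+$ of dimension $2n-1$. The summands correspond to the roots with real part less than $-\delta$ and greater than $\delta$. Property (U) on $(0,\infty)$ shows that $\beta_0$ is injective on $W^-$. Property (U) on $(-\infty,0)$, where the entrance is at infinity, shows that $\beta_1$ is injective on $W^+$. Thus $\dim W^-\le n$ and $\dim W^+\le n-1$. Both are equalities, since the dimensions add up to $2n-1$. Hence $\beta_0|_{W^-}$ and $\beta_1|_{W^+}$ are isomorphisms.

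\emph{Step 3: coupling between the ends.} Write the solution of \eqref{eq:ode} as $w=w^-+w^+(\cdot-\ell)$, with $w^\pm\in W^\pm$. The boundary conditions become
\[
\beta_0(w^-)+\beta_0(w^+(\cdot-\ell))=(0,\dots,0,1),\qquad\beta_1(w^+)+\beta_1(w^-(\cdot+\ell))=0 .
\]
Translation by $-\ell$ on $W^+$ and by $\ell$ on $W^-$ have norm $O(e^{-\delta\ell})$. By Step 2, $w^-=O(1)$ and $w^+=O(e^{-\delta\ell})$ as $\ell\to\infty$. Consequently,
\[
t_\ell=Q(\partial_x)w^-(\ell)+Q(\partial_x)w^+(0)=O(e^{-\delta\ell}).
\]
Together with $|t_\ell|\le\sqrt2$ for all $\ell$, this proves \eqref{eq:rate}.\hfill$\square$

\section{Anisotropic elasticity as a non-characteristic system}\label{app:elasticity}

Consider $\partial_t^2U=\operatorname{div}(\mathsf C\nabla U)+g$ for $U\in\C^d$, where $\mathsf C$ is any constant elasticity tensor, positive definite on symmetric matrices. In velocity--stress form, the matrix $A$ is singular. We remove this defect with two known devices: a null Lagrangian, as in \cite{MS05}, and additional cleaning variables, as in \cite{Mu00}.

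Let $\mathcal E^l:=\Lambda^l(\C^d)\otimes\C^d$ for $0\le l\le d$. We identify $\mathcal E^1$ with $d\times d$ matrices $F$, having symmetric part $F_s$ and skew part $F_a$, and equip it with
\[
\|F\|^2:=\mathsf CF_s:\overline{F_s}+\theta\bigl(|\tr F|^2-\tr(F\overline F)\bigr)
=\mathsf CF_s:\overline{F_s}+\theta\bigl(|\tr F|^2-|F_s|^2+|F_a|^2\bigr).
\]
This form is positive definite for small $\theta>0$. The other spaces $\mathcal E^l$ carry their standard scalar products. Let $\dd$ be the exterior derivative and $\dd^*$ its formal adjoint. For $u$ with values in $\bigoplus_l\mathcal E^l$, consider
\begin{equation}\label{eq:dirac}
\partial_tu-(\dd-\dd^*)u=(g,0,\dots,0).
\end{equation}
Its symbol $H(k)=-(k\wedge)-(k\wedge)^*$ is Hermitian. It is invertible for $k\ne0$, because the complex defined by $k\wedge$ is exact. So \eqref{eq:dirac} is symmetric hyperbolic and every interface is non-characteristic.

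The term in $\theta$ integrates to zero on pairs of gradients, by two integrations by parts. Hence $-\dd^*\dd U=\operatorname{div}(\mathsf C\nabla U)$. Since $\dd\dd U=0$, the solution of \eqref{eq:dirac} is $u=(\partial_tU,\nabla U,0,\dots,0)$. Theorems \ref{thm:cauchy}--\ref{thm:absorption} therefore provide a stable PML for every homogeneous elastic medium and every orientation of the interface, including the unstable examples of \cite{BFJ03}.

\end{document}
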